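\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eo}{\mathbf{e}}
\newcommand{\ho}{\mathbf{h}}
\newcommand{\mer}{\mathsf{m}}
\newcommand{\lon}{\mathsf{l}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\newtheorem{assump}[thm]{Assumptions}

\title{Combinatorial contact homology for closed contact $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

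\begin{document}

\begin{abstract}
We show that every closed contact $3$-manifold has contact forms for which, below any given action, each holomorphic curve of index $1$ in the symplectization is a plane, a cylinder or a pair of pants. We then count these curves. The forms come from open books whose monodromy is an affine map of a flat surface and whose singular orbits each have one prong. Rigid curves correspond to Euclidean quadrilaterals with corners at periodic points. Consequently the contact homology of every closed contact $3$-manifold is the homology of an explicit algebra whose differential is at most quadratic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(Y,\xi)$ is a closed, connected, cooriented contact $3$-manifold. Once a contact form is chosen, symplectic field theory (SFT) \cite{EGH} counts finite energy holomorphic curves $u:\dot\Sigma\to\R\times Y$ asymptotic to closed Reeb orbits. Its basic invariant is the \emph{contact homology} $CH(Y,\xi)$, constructed in \cite{Pardon, BH}. This is the homology of a supercommutative $\Q$-algebra generated by closed orbits. The differential is a virtual count of genus zero curves with one positive puncture and any number of negative punctures. The full theory also allows genus and several positive punctures.

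The analogous counts for Legendrian links in $\R^3$ are well understood. Chekanov's algebra \cite{Chekanov} is combinatorial. Avdek \cite{Avdek} proved that, after an isotopy, every rigid curve is a disk with at most two positive punctures which can be read off a diagram. His theorem is a counterpart of the nice Heegaard diagrams of Sarkar and Wang \cite{SW}. For closed manifolds with a point removed, he determined the Reeb orbits and their indices from a surgery diagram \cite{AvdekDyn}. As far as we know, no general formula for the differential has been available.

\begin{q}\label{Q}
Can contact forms on an arbitrary $(Y,\xi)$ be chosen so that the rigid SFT curves have bounded topology and can be counted combinatorially?
\end{q}

\subsection{Main results}

We answer both parts of the question positively. The first part is the following.

\begin{thm}\label{Thm:Moduli}
There are contact forms $\alpha_r=e^{f_r}\alpha_{r_0}$ for $\xi$, where $0<r\le r_0$ and $f_r$ converges uniformly as $r\to0$, and links $L_r$ of Reeb orbits, with the following property. Given $T>0$, let $r$ be small enough. Then the orbits of action less than $T$ are nondegenerate. Moreover, for every adapted almost complex structure, every connected curve $u$ whose positive ends have total action less than $T$ satisfies:
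\begin{enumerate}
\item $\ind(u)\ge-\chi(\dot\Sigma)$, unless $u$ covers a cylinder over $L_r$.
\item If $\ind(u)=1$ then $\dot\Sigma$ is a plane, a cylinder or a pair of pants. If $\ind(u)=2$ then its genus is at most one.
\end{enumerate}
\end{thm}

The forms come from a special kind of open book. A \emph{flat surface} will be a closed surface with cone points and with charts $x+iy$ whose transitions are $z\mapsto\pm z+c$.

\begin{defn}\label{Def:OnePronged}
A \emph{one-pronged open book} consists of a connected flat surface $X$, a finite set $B\sqcup P$ of \emph{singular points} containing all cone points, and an affine homeomorphism $\phi$ with derivative $\pm\diag(e^\ell,e^{-\ell})$, $\ell>0$, such that:
\begin{enumerate}
\item Each point of $P$ has cone angle $\pi$. These are the \emph{poles}.
\item $B\ne\emptyset$, and each point of $B$ has cone angle at least $2\pi$. The map $\phi$ fixes it and turns its horizontal prongs clockwise through the angle $\pi$.
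\item Let $Y$ be the resulting open book with pages $X\setminus B$ (see Section \ref{Sec:Coords}), and let $L$ be the union of its binding and the orbits of the poles. The components of $L$ generate $H_1(Y;\R)$ as a convex cone.
\end{enumerate}
\end{defn}

\begin{thm}\label{Thm:Exist}
Every $(Y,\xi)$ is supported by a one-pronged open book.
\end{thm}

We now describe the count. Put $X^\circ=X\setminus(B\cup P)$. Let $\widetilde X$ be the metric completion of its universal cover, and let $\Gamma$ be the group of lifts of powers of $\phi$. A lift $g$ of $\phi^k$ has \emph{degree} $k$. It is \emph{direct} or \emph{flipping} according to the sign in its derivative $\pm\diag(e^{k\ell},e^{-k\ell})$. A \emph{pivot} is an element $g$ with a fixed point $p_g$, of one of two kinds:
\begin{itemize}
\item \emph{regular}: $p_g$ is nonsingular and $\deg g>0$;
\item \emph{singular}: $p_g$ is singular, $g$ turns its horizontal prongs clockwise through $\pi$, and $\deg g$ is $1$ or $0$ according as $p_g$ lies over $B$ or $P$.
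\end{itemize}
Conjugacy classes of regular pivots correspond to closed orbits of the suspension flow of $X^\circ$, including multiple covers. Write $m(g)$ for the covering multiplicity.

\begin{defn}
A \emph{kite} is a pair of pivots $(a,b)$ such that $ab$ is a regular pivot, and both $(p_a,p_b,p_{ab})$ and $(p_a,p_b,p_{ba})$ span nondegenerate Euclidean triangles in $\widetilde X$ with no singular points other than vertices. It is \emph{rising} or \emph{falling} according as the segment $p_ap_b$ has positive or negative slope. Kites are taken up to simultaneous conjugation and up to exchanging $a$ with $b$.
\end{defn}

Take a symbol $q_{g,o}$ for each regular pivot $g$ and each orientation $o$ of the horizontal direction, and identify symbols related by the action of $\Gamma$. If $g$ is direct, let $q_{g,o}=-q_{g,-o}$ be odd. If $g$ is flipping, let $q_{g,o}=q_{g,-o}$ be even. The symbols of bad orbits then vanish. Let $\A$ be the free supercommutative $\Q$-algebra on the others, and set $q_{g,o}=1$ for singular pivots.

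Order each kite so that $a$ is direct if either pivot is, and let $o$ point from $p_a$ towards $p_b$. Omitting kites that involve a bad orbit, define
\begin{equation}\label{Eq:Main}
\partial=\sum_{\text{rising}} m(ab)\,q_{a,o}\,q_{b,o}\,\frac{\partial}{\partial q_{ab,o}},\qquad
\Delta=\sum_{\text{falling}} m(a)m(b)\,q_{ab,o}\,\frac{\partial}{\partial q_{b,o}}\frac{\partial}{\partial q_{a,o}}.
\end{equation}
The value of either operator on a monomial is found by a finite search (Lemma \ref{Lem:Kites}).

\begin{thm}\label{Thm:Main}
For any one-pronged open book supporting $(Y,\xi)$ we have $\partial^2=0$, and there is an isomorphism of $\Z/2$-graded algebras
\[
CH(Y,\xi)\cong H(\A,\partial).
\]
\end{thm}

The proof counts the rigid curves of every topological type. This gives a statement about the full theory, conditional on its foundations (see \cite{Ishikawa} for one approach).

\begin{cor}\label{Cor:SFT}
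Consider any construction of all-genus SFT having properties (F1) and (F2) of Section \ref{Sec:Conventions}. For every $k$, its homology modulo $\hbar^k$ is that of $(\A[\hbar]/\hbar^k,\ \partial+\hbar\Delta)$.
\end{cor}

\subsection{Curve counting}

The horizontal line field gives a section of $\xi^{\otimes2}$ which vanishes exactly along $L$, and does so positively. The index of a curve is therefore $-\chi$ plus its intersection number with $L$. After deleting the intersection points, every rigid curve becomes a thrice-punctured sphere.

In the flat coordinates the Cauchy--Riemann equation is linear. As in \cite{Avdek}, its solvability is governed by an obstruction in a first cohomology group. Here the group has twisted coefficients and is one-dimensional, so Hodge theory produces at most one solution. A reflection symmetry shows that this solution consists of two straight triangles.

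\subsection{Related work and additional context}

\subsubsection{Earlier computations}
Bourgeois, Ekholm and Eliashberg \cite{BEE} express the linearized contact homology of a Weinstein fillable manifold through the Legendrian algebra of an attaching link. Cieliebak and Latschev \cite{CL} relate the SFT of unit cotangent bundles to string topology. Colin and Honda \cite{CH} obtain parts of contact homology from pseudo-Anosov open books with fractional Dehn twist coefficient at least $2/n$, where $n$ is the number of boundary prongs. Our open books have coefficient $1/n$ and have poles, which is why they exist for all contact structures. Products on fixed point Floer homology were computed for Dehn twists in \cite{YZ}.

\subsubsection{Ideas that we borrow}
The smoothing of singular orbits and the filling in of the binding follow Cotton-Clay \cite{CC} and Zung \cite{Zung}. The use of a stable Hamiltonian limit follows Wendl \cite{WendlOB}, and the use of direct limits follows \cite{CH}. The proof of Theorem \ref{Thm:Exist} starts from Thurston's construction with two multitwists \cite{Thurston}. The surfaces swept out by our curves are versions of Fried's transverse pairs of pants \cite{Fried}. Such pants are built from parallelograms in \cite{DS}, and they appear in Heegaard Floer theory in \cite{AT}.

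\subsection{Organization of this article}

Section \ref{Sec:Background} fixes conventions and proves Theorem \ref{Thm:Exist}. Section \ref{Sec:Forms} constructs the contact forms, and Section \ref{Sec:Index} computes indices. Section \ref{Sec:Count} counts the rigid curves and works an example. The remaining proofs are completed in Section \ref{Sec:Proofs}.

\section{Background and one-pronged open books}\label{Sec:Background}

\subsection{Conventions}\label{Sec:Conventions}

The index of a curve is
\[
\ind(u)=-\chi(\dot\Sigma)+2c_1(u^*\xi)+\textstyle\sum\CZ(\gamma^+)-\sum\CZ(\gamma^-),
\]
and its energy is $\int u^*d\alpha$. An end is \emph{even} or \emph{odd} according to the parity of its Conley--Zehnder index. Unbranched covers of orbit cylinders are called \emph{trivial cylinders}. A rigid curve $u$ with positive end $\gamma$ contributes $\pm m(\gamma)/|\mathrm{Aut}\,u|$ times the product of its negative ends to $\partial_{CH}q_\gamma$. We use SFT compactness \cite{BEHWZ} and the following facts.

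\begin{enumerate}
\item[(F1)] The virtual count of a regular compactified moduli space is its signed count \cite[Theorem 1.1]{Pardon}. Suppose instead that the space consists of unbroken curves with stable domains and is a closed manifold with an obstruction bundle. Then a single Kuranishi chart covers it, so its virtual count is the Euler number of that bundle.
\item[(F2)] Monomials of action less than $T$ span a subcomplex, with homology $CH^{<T}(\alpha)$. If $\alpha'\le C\alpha$, counting index $0$ curves in a cobordism gives a map $CH^{<T}(\alpha)\to CH^{<CT}(\alpha')$. These maps are functorial, and the direct limit is $CH(Y,\xi)$ \cite[Section 1]{Pardon}.
\item[(F3)] Consider a Cauchy--Riemann operator on a line bundle over a punctured sphere, with nondegenerate ends. If it has index $0$ and no even end, it is invertible. If it has index $1$ and exactly one even end, it is surjective, and nonzero elements of its kernel have no zeros and have extremal winding at every end. Likewise, genus zero curves of index $1$ with exactly one even end are immersed and regular \cite{HWZ}, \cite[Theorem 1, Proposition 2.2]{WendlAT}.
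\end{enumerate}

\subsection{Coordinates}\label{Sec:Coords}

Let $M=(\R\times X^\circ)/(t+1,z)\sim(t,\phi z)$, oriented by $dt\wedge dx\wedge dy$. Each page has a flat metric and a complex structure, with local coordinate
\[
w=e^{\ell t}x+ie^{-\ell t}y .
\]
In the coordinates $(t,w)$ the suspension flow is $W_0=\partial_t+V_0$, where $V_0(w)=\ell\bar w$.

Center $w=|w|e^{i\theta}$ at a singular point, with $\theta\in\R$. The corresponding end of $M$ is obtained by dividing the $(t,\theta)$-plane by the translations
\[
\mer=(\nu,\pi),\qquad \lon=(n,0).
\]
For a point of $B$ with cone angle $n\pi$ we have $\nu=1$. For a pole of period $n$ we have $\nu=0$. Put
\[
\zeta=w^2,\qquad\psi=2\theta,\qquad\vartheta=t-\nu\psi/2\pi\in\R/n\Z .
\]
Adding the circle $\zeta=0$ turns each end into a solid torus with coordinates $(\vartheta,\zeta)$ and meridian $\mer$. We call it a \emph{tube}. This defines $Y$ and $L=Y\setminus M$. The cores with $\nu=1$ form the binding.

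\subsection{Pivots and kites}

We identify $\Gamma$ with $\pi_1M$. A loop has class $g$ if it lifts to a path from $(t,z)$ to $(t+\deg g,g^{-1}z)$. The singular pivots are then the conjugates of the meridians. They are flipping.

The space $\widetilde X$ is CAT(0), its geodesics are finite chains of straight segments, and $\Gamma$ maps geodesics to geodesics. An element fixing two points therefore fixes a straight segment, so it has degree zero and is the identity. Hence:
\begin{itemize}
\item distinct closed orbits of $W_0$ are not freely homotopic in $M$;
\item no closed orbit of $W_0$ is freely homotopic into a tube;
\item distinct nontrivial classes $\lon^k\mer^j$, in the same tube or in different tubes, are not conjugate.
\end{itemize}

\begin{lemma}\label{Lem:Kites}
Let $(a,b)$ be a kite, with $p_a=(0,0)$ and $p_b=(x_b,y_b)$. Let $\Lambda_a,\Lambda_b$ be the horizontal eigenvalues of $a,b$. Then
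\begin{equation}\label{Eq:Kite}
p_{ab}=\kappa\,(\Lambda_ax_b,\ y_b),\qquad p_{ba}=\kappa\,(x_b,\ \Lambda_ay_b),\qquad\kappa=\frac{\Lambda_b-1}{\Lambda_a\Lambda_b-1}.
\end{equation}
The two triangles lie on opposite sides of $p_ap_b$. The point $p_{ab}$ lies on the right of this directed segment exactly when the kite is rising. Falling kites have regular pivots. There are finitely many kites with $\deg ab$ bounded.
\end{lemma}

\begin{proof}
Solving for the fixed points gives \eqref{Eq:Kite}. The statements about sides follow because $\kappa(\Lambda_a-1)>0$ for all signs of $\Lambda_a,\Lambda_b$. A singular pivot $a$ turns $p_{ba}$ clockwise to $p_{ab}$, so its kite is rising. The same holds for $b$.

For finiteness, conjugate so that $1\le|y_b/x_b|<e^{2\ell}$. The kite contains no disk of radius greater than the diameter of $X$, so \eqref{Eq:Kite} bounds the length of $p_ap_b$. There are finitely many segments of bounded length between points of bounded period. The segment and the two degrees determine the kite.
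\end{proof}

\subsection{Proof of Theorem \ref{Thm:Exist}}

\emph{Step 1: Reduction to a braid.}
By \cite[Corollaire 5]{Giroux} and \cite{Bennequin}, $\xi$ is supported by the pullback of the disk open book of $S^3$ under a simple $3$-fold cover branched along a closed braid. Choose knots in $Y$, positively transverse to the pages, which represent a basis of $H_1(Y;\R)$ and its negative. After a perturbation, their images and the branch set form the closure of a braid $\beta\in\Mod(\mathbb D,Q)$, with $Q=\{z_1,\dots,z_m\}$ and $m\ge2$.

It suffices to find a one-pronged open book with page $\mathbb D$ and with $Q\subset P$, whose monodromy relative to $Q$ is $\beta$. Indeed, its pullback is again one-pronged. A ramified preimage of a pole has angle $2\pi$ and is regarded as nonsingular. The other preimages are poles, and the cover is unramified along the binding. The chosen knots are components of $L$, which gives condition (3).

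\smallskip
\emph{Step 2: A flat sphere.}
Take the rectangle $[0,m]\times[0,1]$ and fold each of its $2m+2$ unit boundary edges in half. This gives a flat sphere $X_0$ with a pole at each midpoint and one further cone point $\infty$, of angle $2m\pi$. Blowing up $\infty$ gives $\mathbb D$. Let $z_j$ be the top pole of the $j$th unit square for odd $j$, and its bottom pole for even $j$.

We use piecewise affine homeomorphisms which preserve $Q$ and the set of poles and are affine near $\infty$. Each comes with a lift to $\R$ of its action on the circle of directions at $\infty$, and so defines an element of $\Mod(\mathbb D,Q)$.

The horizontal and vertical cylinder decompositions give affine multitwists $U_1,U_2$, with derivatives $\left(\begin{smallmatrix}1&4m\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$. We give them the lifts fixing the horizontal and the vertical prongs respectively. Each core curve encloses at most one point of $Q$. So the group $\mathcal K=\langle U_1,U_2\rangle$ is trivial in $\Mod(\mathbb D,Q)$. The element $\Phi=U_1U_2$ has an expanding direction $\mathbf u$ in the first quadrant and a contracting direction $\mathbf s$ in the second. Its lift fixes their prongs. Choose linear coordinates $(x,y)$ with $D\Phi=\diag(\lambda,\lambda^{-1})$ and $\lambda>1$.

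The straight segments $z_jz_{j+1}$ form an embedded chain, so the half twists $\sigma_j$ about them generate $\Mod(\mathbb D,Q)$. A thin neighborhood of such a segment is a flat cylinder with one boundary circle folded. We represent $\sigma_j^{\pm1}$ by shearing this cylinder through half a turn.

\smallskip
\emph{Step 3: Monotone maps.}
Let $\widehat X_0$ be the orientation double cover. Call $g$ \emph{monotone} if it has a lift $\hat g$ with $\partial_x(x\circ\hat g)>0$ everywhere. The $\mathbf s$-prongs divide the lifted circle at $\infty$ into sectors. A monotone $g$ carries each $\mathbf u$-prong a definite number $j(g)\in\Z$ of sectors counterclockwise. For large $i$, the elements $U_1^{-i}$ and $U_2^{-i}$ are monotone, with $j=1$ and $j=-1$ respectively.

The derivative of the lift of $\sigma_j^{\pm1}$ takes two values, the identity and a shear $S$. The segment from $\mathbf u$ to $S\mathbf u$ determines a proper closed arc in $\R\mathrm P^1$ with endpoint $\mathbf u$. If $k\in\mathcal K$ and $Dk^{-1}\mathbf s$ is outside this arc, then $k\sigma_j^{\pm1}$ is monotone. Such a $k$ exists. The directions $U_1^i\mathbf s$ and $U_2^i\mathbf s$ lie on opposite sides of $\{\mathbf u,\mathbf s\}$ for large $i$, and powers of $\Phi$ move them towards $\mathbf u$ from both sides.

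So $\beta$ is represented by a product $g_1\cdots g_N$ of monotone maps with $\sum j(g_i)=-1$. It is also represented by
\[
f=(\Phi^kg_1\Phi^k)\cdots(\Phi^kg_N\Phi^k).
\]
For large $k$ we have $j(f)=-1$. Also $\lambda^{-2Nk}D\hat f$ is uniformly close to $\diag(c,0)$ and $\lambda^{-2Nk}D\hat f^{-1}$ is uniformly close to $\diag(0,c)$, where $c$ ranges over a fixed finite set of positive numbers.

\smallskip
\emph{Step 4: Straightening $f$.}
Consider the anti-invariant part of the first cohomology of $\widehat X_0$ relative to the singular points. On it, $\lambda$ is a simple eigenvalue of $\widehat\Phi^*$ and all other eigenvalues have smaller modulus \cite[Theorem 5.3]{McMullen}. The spectral projection is
\[
\Pi(\eta)=\frac{\int\eta\wedge dy}{\int dx\wedge dy}\,[dx].
\]
Monotonicity gives $\int\hat g_i^*dx\wedge dy>0$. Hence $\lambda^{-2Nk}\hat f^*$ converges to a positive multiple of $\Pi$. For large $k$, therefore, $\hat f^*$ has an eigenvector $[dx']$ close to $[dx]$, with eigenvalue $\Lambda>1$. In the same way $(\hat f^{-1})^*$ has an eigenvector $[dy']$ close to $[dy]$, with eigenvalue $\Lambda'>0$.

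Represent these classes by forms that are constant on the triangles of a fixed triangulation by saddle connections. They are uniformly close to $dx$ and $dy$, so they define a new flat structure with the same cone angles. We work in this structure.

We have $\hat f^*dx'=\Lambda(dx'+dF)$, where $F$ is anti-invariant and vanishes at the singular points. By Step 3 this form is positive along horizontal leaves. Moving each point by $F$ along its horizontal leaf therefore defines a homeomorphism $S_1$, with $S_1^*dx'=dx'+dF$ and $S_1^*dy'=dy'$. It is isotopic to the identity through maps fixing the singular points and the horizontal prongs. Likewise there is a vertical slide $S_2$ with $(\hat f^{-1})^*dy'=\Lambda'S_2^*dy'$.

Then $\phi=S_2fS_1^{-1}$ is affine with derivative $\pm\diag(\Lambda,1/\Lambda')$, and $\Lambda=\Lambda'$ by area. It represents $\beta$. Since $S_1$ fixes the horizontal prongs and $S_2$ fixes the vertical ones, $j(\phi)=j(f)=-1$. This is condition (2). \qed

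\section{Contact forms and almost complex structures}\label{Sec:Forms}

Fix a one-pronged open book supporting $(Y,\xi)$.

\subsection{Smoothing the flow}

Choose a smooth even function $G$ of $w\in\C$ with the following properties.
\begin{itemize}
\item $G$ equals $G_0=\frac\ell2\operatorname{Im}\zeta$ for $|w|\ge1$, and equals $G(0)+\frac12|w|^2$ near $0$.
\item As a function of $\zeta\ne0$ it has one critical point. This is a nondegenerate saddle, whose level set contains a loop around $0$ inside $\{|w|<1\}$.
\item Its radial derivative is positive along the ray $\psi=\pi/2$.
\end{itemize}
One obtains $G$ by pressing a dimple into the graph of $G_0$. Let $\Omega_0$ be the Euclidean area form in $w$. Let $\Upsilon$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $r>0$ put
\[
G_r(w)=r^2G(w/r),\quad \Upsilon_r=1-(1-r)\Upsilon(|w|/r),\quad\Omega_r=\Omega_0/\Upsilon_r,\quad\iota_{V_r}\Omega_r=dG_r .
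\]
The fields $V_r$ are odd, are uniformly Lipschitz in $w$, and equal $V_0$ for $|w|\ge2r$. On a \emph{central zone} $|w|\le\mathrm{const}\cdot r$ we have $V_r=-irw$. The nonconstant closed orbits of $V_r$ have periods at least $\mathrm{const}/r$.

Replacing $V_0$ by $V_r$ in each tube gives a smooth vector field $W_r$ on $Y$. Each tube contains its core $\eo$, which is elliptic, and a positive hyperbolic orbit $\ho$ through the saddle. Both have degree $n$, if we define $\deg\eo=n$.

Fix $N$. An orbit of degree at most $N$ that meets $\{|w|\le2r\}$ stays in the tube when $r$ is small. So for small $r$ the closed orbits of $W_r$ of degree at most $N$ are the iterates $\eo^k$ and $\ho^k$ and the closed orbits of $W_0$. We call the latter \emph{regular}. All of these orbits are nondegenerate. In the framing given by $\zeta$,
\begin{equation}\label{Eq:CZ}
\CZ(\eo^k)=-1,\qquad\CZ(\ho^k)=0 .
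\end{equation}

\subsection{The contact forms}

\begin{prop}\label{Prop:Forms}
There is a smooth family of contact forms $\alpha_r$, $0<r\le r_0$, supported by the open book, such that:
\begin{enumerate}
\item The Reeb field of $\alpha_r$ is a positive multiple of $W_r$, and $\alpha_r(W_r)\ge1$.
\item Outside the sets $\{|w|\le2r\}$, $\alpha_r$ equals a fixed form $\alpha$ with $d\alpha=dx\wedge dy$.
\item In each tube, the actions of $\eo$ and $\ho$ have a common positive limit as $r\to0$.
\item After a Gray isotopy, $\alpha_r=e^{f_r}\alpha_{r_0}$, where $f_r$ converges uniformly as $r\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
In a tube, $dx\wedge dy=d\beta_0$ with $\beta_0=\frac14|w|^2d\psi+G_0\,dt$. Subtracting the differentials of cutoffs of $\beta_0$ gives a closed $2$-form on $Y$. By Definition \ref{Def:OnePronged}(3), this form becomes exact after adding a positive multiple of the Thom form of each component of $L$. So $dx\wedge dy$ has a primitive $\alpha$ on $M$ which in each tube, after shrinking it, is
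\[
\alpha=\beta_0+A\,d\vartheta+\mu\,d\psi/2\pi,\qquad\mu>0,
\]
for constants $A,\mu$ depending on the tube.

Let $b_r(|w|)$ satisfy $b_r'=\pi|w|/\Upsilon_r$ and equal $\frac\pi2|w|^2$ for $|w|\ge2r$. In the tubes, replace $\alpha$ by
\[
\alpha_r^\circ=A\,d\vartheta+(\mu+b_r)\,d\psi/2\pi+G_r\,dt .
\]
Its differential is $\Omega_r+dG_r\wedge dt$, whose kernel is spanned by $W_r$. Rescaling $w$ by $r$ shows that on $\{|w|\le2r\}$ the functions $b_r$ and $G_r$ are $O(r)$, and their $r$-derivatives are bounded. The functions $d\psi(W_r)$ and $d\vartheta(W_r)$ are uniformly bounded. So after adding one large multiple of $dt$ to $\alpha$ we have $\alpha_r^\circ(W_r)\ge1$ for all small $r$. This keeps $\mu$ positive, and we may assume $A\ge2$.

In the central zone, $W_r$ is annihilated by the closed form
\[
\eta=\frac{d\psi}{2\pi}+\frac{r}{\pi+\nu r}\,d\vartheta .
\]
There $\alpha_r^\circ=A_r\,d\vartheta+g_r(|w|)\,\eta$. The constant $A_r=A+O(r)$ has bounded $r$-derivative, and $g_r$ is increasing with $g_r(0)=\mu+O(r)>0$. Replace $g_r$ by a function with positive derivative for $w\ne0$, which agrees with it near the edge of the zone and is a multiple of $|\zeta|^2$ near the core. The result is a smooth contact form $\alpha_r$ on $Y$, and its value on $W_r$ is unchanged. Its Reeb field is positively tangent to the binding and positively transverse to the pages, so its kernel is isotopic to $\xi$ \cite{Giroux}. Properties (1)--(3) follow.

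In Gray's theorem, $|\partial_rf_r|$ is at most the maximum of $|(\partial_r\alpha_r)(W_r)|/\alpha_r(W_r)$. This is uniformly bounded by the estimates above and because $\eta(W_r)=0$. This proves (4).
\end{proof}

\subsection{A stable Hamiltonian limit}\label{Sec:SHS}

Let $J_M$ be the almost complex structure on $\R_s\times M$ which sends $\partial_s$ to $W_r$ and restricts to the given complex structure on each page. The function
\[
Z=e^{2\pi(s+it)}
\]
is holomorphic. Both $J_M$ and $Z$ extend smoothly over the orbits of the poles.

In the central zone of a binding component, put $\rho=|\zeta|^{\pi/(\pi+r)}$. Then $d\log\rho+2\pi i\eta$ has type $(1,0)$. Let $c(\rho)$ increase from $0$ near the core to $1$ near the edge of the zone, and set
\[
\lambda_0=dt-(1-c)\eta,\qquad s'=s+\frac1{2\pi}\int_\rho^\infty(1-c)\,d\log\rho .
\]
Elsewhere put $\lambda_0=dt$ and $s'=s$. Then $ds'+i\lambda_0$ also has type $(1,0)$. So $J_M$ extends smoothly over $\rho=0$ in the coordinates $(s',\vartheta,\rho e^{i\psi})$. A radial reparametrization of the zone, which preserves $W_r$, identifies this completion with $\R\times Y$. Call the extended structure $J_0$.

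Near the binding, $\rho\exp(2\pi i\int\eta)$ and the quotient of $Z$ by it are local holomorphic coordinates. Removal of singularities now gives the following, at poles as well. A $J_0$-holomorphic disk meeting $\R\times L$ once, transversely, is the same as a $J_M$-holomorphic punctured disk in the class $\mer$ on which $w\to0$ and $Z$ extends with order $\nu$.

We have $\lambda_0(W_r)=1$, and $d\lambda_0$ is a nonnegative multiple of $d\alpha_r$. Hence
\[
(d\alpha_r,\lambda_\delta),\qquad\lambda_\delta=(1-\delta)\lambda_0+\delta\alpha_r,\qquad0\le\delta\le1,
\]
is a path of stable Hamiltonian structures with Reeb direction $W_r$. The form $\lambda_\delta$ is contact for $\delta>0$, and $J_0$ is adapted to $\lambda_0$. For all $\delta$, Stokes' theorem for $\alpha_r$ bounds the energy and the negative ends of a curve in terms of its positive ends.

\section{Index computations}\label{Sec:Index}

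\begin{assump}\label{Assump}
From now on $T$ is fixed and $r$ is small in terms of $T$. Curves are connected and nonconstant, and their positive ends have total $\alpha_r$-action less than $T$. In this section the almost complex structure is any one adapted to any $\lambda_\delta$.
\end{assump}

Suppose that $u$ does not cover a cylinder over $L$. Then it has a finite number $u\cdot L$ of intersections with $\R\times L$, counted with positive multiplicities. At an end on some $\eo^k$, let $j$ be the winding number of $\zeta$. By \eqref{Eq:CZ} and \cite{HWZ}, we have $j\le-1$ at a positive end and $j\ge0$ at a negative end.

\begin{prop}\label{Prop:Index}
If $u$ does not cover a cylinder over $L$, then
\begin{equation}\label{Eq:Index}
\ind(u)=-\chi(\dot\Sigma)+u\cdot L+\sum_{\substack{\text{positive ends}\\\text{on }L}}(-1-j)+\sum_{\substack{\text{negative ends}\\\text{on }L}}(1+j).
\end{equation}
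A cover of a cylinder over $L$ with genus $g$ and $k$ negative ends has index $2g-2+2k$.
\end{prop}

\begin{proof}
Identify $\xi$ with $TY/\R W_r$. The horizontal line field of the pages defines a nowhere vanishing section of $\xi^{\otimes2}$ over $M$. In a tube the horizontal direction is $w\,\partial_\zeta$, so this section is a positive multiple of $\zeta$. It therefore extends to $Y$ with a positive simple zero along $L$.

Use the section to frame $\xi^{\otimes2}$ along the orbits in $M$. Each then has $\CZ=0$. Use the $\zeta$-framing along $L$. Counting zeros gives $2c_1(u^*\xi)=u\cdot L-\sum_+j+\sum_-j$. Both formulas now follow from \eqref{Eq:CZ}.
\end{proof}

\begin{lemma}\label{Lem:Classify}
Suppose that $u$ does not cover a cylinder over $L$ and is not a trivial cylinder. Then $\ind(u)\ge1$. If $\ind(u)=1$, then:
\begin{enumerate}
\item $u$ is a plane, a cylinder or a pair of pants.
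\item If $u$ has a negative end on $L$, it is a cylinder from $\ho^k$ to $\eo^k$ with $u\cdot L=0$.
\item If all ends are regular, then $u$ meets $\R\times L$ transversely, and deleting the intersection points leaves a thrice-punctured sphere. Either $u$ has one positive end, or it has two positive ends and one negative end. It is simple if its energy is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Each end has a class in $\Gamma$. This is a regular pivot, or $\lon^k$ for $\ho^k$, or $\lon^k\mer^j$ for $\eo^k$. None of these is conjugate to a power of a meridian. So a plane meets $\R\times L$ in at least two distinct points, and has index at least $1$.

Consider a cylinder with $u\cdot L=0$. The classes of its ends cannot be mutually inverse, so it has one end of each sign and the two classes are conjugate. If they are regular, the two orbits coincide. Otherwise both classes equal $\lon^k\mer^j$, and the winding bounds force $j=0$ and force the positive end to be $\ho^k$. So the cylinder runs from $\ho^k$ to $\eo^k$, or else it has zero energy and is trivial. With \eqref{Eq:Index}, this proves $\ind(u)\ge1$ and (2).

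The total degree of the classes of the positive ends equals that of the negative ends plus the number of intersections with the binding. By \eqref{Eq:Index}, a once-punctured torus of index $1$ has $u\cdot L=0$, and has $j=-1$ if its end is on $L$. The class of its end then has positive degree, since $n\ge2$ on the binding. This is impossible, which proves (1).

The same degree count shows that a curve as in (3) with at least two positive ends has a negative end. Finally, a $k$-fold cover of a curve with hyperbolic ends has at least $k$ times its index. This gives simplicity.
\end{proof}

\begin{lemma}\label{Lem:Buildings}
Consider a connected holomorphic building of index $i\le1$. Suppose it has genus zero and one positive end, or has no positive end on $L$. Then it has no nodes, and it has exactly $i$ components other than trivial cylinders.
\end{lemma}

\begin{proof}
Every nonconstant component has nonnegative index. A node between such components adds $2$ to the index. A connected union of constant components, of genus $g$ and attached at $k$ nodes, adds $2g-2+2k\ge2$. So there are no nodes.

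A nontrivial component of index $0$ covers a cylinder over $L$ and has at least two positive ends. This cannot occur under the first hypothesis. Under the second, take a highest such component. Each of its positive ends leads up to a negative end on $L$ of another nontrivial component. That component either is a cover of index at least $2$, or by \eqref{Eq:Index} has index at least the number of its negative ends on $L$. The total index is then at least $2$.
\end{proof}

\section{Counting rigid curves}\label{Sec:Count}

In this section we count the curves of Lemma \ref{Lem:Classify}(2) and (3) for the structure $J_0$.

\subsection{Reduction to thrice-punctured spheres}

Let $u$ be as in Lemma \ref{Lem:Classify}(3), with positive energy. Delete its intersections with $\R\times L$ and identify the domain with $\Sigma=\C\setminus\{0,1\}$. We arrange that $\infty$ is the only positive end, or else the only negative end, and call $u$ \emph{rising} or \emph{falling} accordingly.

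Take the standard loops about $0$ and $1$, based on the interval $(0,1)$. Orient them counterclockwise if $u$ is rising and clockwise if it is falling. Their classes are pivots $a,b$, and $ab$ is a regular pivot. The pair $(a,b)$ is defined up to conjugation, and relabelling by $z\mapsto1-z$ exchanges $a$ and $b$. Since $Z$ is holomorphic,
\begin{equation}\label{Eq:Z}
Z\circ u=\mathrm{const}\cdot\big(z^{\deg a}(z-1)^{\deg b}\big)^{\pm1},
\end{equation}
with exponent $+1$ for rising curves. We have $p_a\ne p_b$, since $u$ has positive energy.

Fix such a pair $(a,b)$ and a type, rising or falling. The definition of $J_M$ makes sense with any odd vector field $V$ that equals $V_0$ away from $w=0$ in place of $V_r$. Let $\N(V)$ be the set of holomorphic maps $\Sigma\to\R\times M$, modulo translation in $s$, which have classes $(a,b)$, satisfy \eqref{Eq:Z}, converge to the appropriate orbits at regular punctures, and have $w\to0$ at singular punctures. By Section \ref{Sec:SHS}, the $J_0$-curves that we want to count form the sets $\N(V_r)$.

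\subsection{The linear equation}

\begin{prop}\label{Prop:Linear}
The set $\N(V_0)$ is a single regular point if $(a,b)$ is a kite of the given type. Otherwise it is empty.
\end{prop}

\begin{proof}
Lift $u$ to the universal cover $\widetilde\Sigma$. It becomes a triple $(s,t,v)$, where $v:\widetilde\Sigma\to\widetilde X$ is equivariant. By \eqref{Eq:Z}, $t=t_0+\tau$ for a fixed function $t_0$ and a constant $\tau\in\R$. Let $(x,y)$ be the composition of $v$ with the developing map. The Cauchy--Riemann equation is
\begin{equation}\label{Eq:Linear}
dy=e^{2\ell t}*dx=e^{2\ell\tau}\,e^{2\ell t_0}*dx .
\end{equation}

\emph{Solutions in the plane.} We first solve \eqref{Eq:Linear} for equivariant maps to $\R^2$. The forms $dx$ and $dy$ take values in mutually dual flat real line bundles $\LL$ and $\LL^{-1}$ over $\Sigma$. Equivariance prescribes their cohomology classes, and so prescribes $E=\int dx\wedge dy$.

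The monodromy of $\LL$ about each puncture differs from $1$. Hence $H^1(\Sigma;\LL)$ is one-dimensional, equals its compactly supported version, and is dual to $H^1(\Sigma;\LL^{-1})$. Give $\LL$ the metric $e^{\ell t_0}|\cdot|$ and give $\Sigma$ cylindrical ends. Each class then has a unique $L^2$ harmonic representative, which decays exponentially \cite{APS}.

Equation \eqref{Eq:Linear} says that $dx$ is harmonic and that $e^{2\ell\tau}e^{2\ell t_0}*dx$ lies in the class prescribed for $dy$. By duality, the second condition for $dx\ne0$ is
\[
e^{2\ell\tau}\int e^{2\ell t_0}\,dx\wedge*dx=E .
\]
So a nonconstant solution $(\tau,x,y)$ exists exactly when $E>0$, and it is then unique.

\emph{Regularity.} By the Hodge decomposition, the operator
\[
D(\dot x,\dot y)=d\dot y-e^{2\ell t}*d\dot x
\]
is injective, and its image is the kernel of $F(\theta)=\int dx\wedge\theta$. The $\tau$-derivative of the equation is $-2\ell\,dy$, on which $F$ takes the value $-2\ell E\ne0$. So the solution is regular.

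\emph{The shape of the solution.} Let $I\subset\widetilde\Sigma$ be a lift of one of the three arcs of the real axis. Along $I$ the function $t$ has a constant value $t_I$, and the reflection $\iota$ in $I$ satisfies $t\circ\iota=2t_I-t$. Equation \eqref{Eq:Linear} shows that $\iota^*dy$ is again an $L^2$ harmonic form with values in $\LL$. It is therefore a multiple of $dx$. Restricting to $I$, we see that $(x,y)$ maps $I$ into a straight line.

Let $H\subset\widetilde\Sigma$ be a lift of the upper or lower half-plane. The function $t$ is bounded on $H$, so $(x,y)|_H$ is quasiregular, hence open. It extends continuously to the three vertices of $H$, sending them to the developed fixed points. Its image is a bounded open set whose frontier lies in three lines. So the lines bound a triangle, the image is the interior of this triangle, and each side of $H$ maps into the corresponding side. The map thus has degree one. It is a quasiconformal homeomorphism, and it extends to a homeomorphism of the closures.

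\emph{Lifting to $\widetilde X$.} Apply this to the two lifts $H$ adjacent to the base interval. If the solution comes from a map $v$, their images show that $(a,b)$ is a kite. For a rising curve, the deck transformation corresponding to $a$ moves clockwise about the puncture and takes the vertex fixed by $ba$ to the vertex fixed by $ab$. Since $v$ preserves orientation, $p_{ab}$ lies on the right of $p_ap_b$. For a falling curve it lies on the left. By Lemma \ref{Lem:Kites} the types agree.

Conversely, let $(a,b)$ be a kite of the given type. Map the two half-planes to its two triangles, preserving orientation, and extend equivariantly. This shows that $E$ is the area of the kite, so a solution exists. Its two triangles are the developed triangles of the kite, so it lifts to $\widetilde X$ over both half-planes. The element $a$ maps the side $p_ap_{ba}$ to $p_ap_{ab}$, and $b$ maps $p_bp_{ab}$ to $p_bp_{ba}$. The lift therefore extends equivariantly, and it avoids the singular points.
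\end{proof}

\subsection{Turning on the smoothing}

For $\sigma\in[0,1]$, let $V^\sigma$ be the Hamiltonian vector field of $(1-\sigma)G_0+\sigma G_r$ for the area form $\Omega_0/(1-\sigma+\sigma\Upsilon_r)$. These fields connect $V_0$ to $V_r$ and have the following properties.
\begin{itemize}
\item They are smooth and odd in $w$, are uniformly Lipschitz, and equal $V_0$ for $|w|\ge2r$.
\item They cross the ray $\psi=\pi/2$ only clockwise. So the flow has no closed orbit in the class $\mer$.
\item Their linearizations at $0$ rotate with speed at most $1<\pi$. So on functions with $w(t+1)=-w(t)$ the asymptotic operator is nondegenerate for all $\sigma$. Solutions decaying at a negative end have winding at least $\frac12$, and those decaying at a positive end have winding at most $-\frac12$.
\end{itemize}
For a curve $u$, let $\nabla v$ denote the part of $du$ tangent to the pages, projected along $\partial_s$ and the flow.

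\begin{lemma}\label{Lem:Montel}
Consider holomorphic maps to $\R\times M$, for any of the fields $V^\sigma$, defined on $\Sigma$ or on a cylinder, with a given bound on $|dt|$. Their projections to $M$ are equicontinuous. Given $R$ and a tube, there is a thinner tube such that if $u(z)$ lies in the thinner tube, then the ball of radius $R$ about $z$ maps into the given one. These bounds are independent of $r$ and $\sigma$.
\end{lemma}

\begin{proof}
Work on a disk of radius $2R$ in the universal cover of the domain, and project along flow lines to one page. The flow for bounded time is uniformly bi-Lipschitz, so the result is a uniformly quasiregular map to $X^\circ$. Apply Sto\"ilow factorization \cite[Section 5.5]{AIM} and the Schwarz lemma. On the concentric disk of radius $R$, they give a uniform modulus of continuity for the complete hyperbolic metric of $X^\circ$.
\end{proof}

\begin{prop}\label{Prop:Deform}
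For small $r$, the set $\N(V_r)$ is a single regular curve if $(a,b)$ is a kite of the given type. Otherwise it is empty.
\end{prop}

\begin{proof}
A loop around a regular puncture cannot map into a tube. Away from the ends at singular punctures, each point of $\Sigma$ lies at bounded distance from such a loop of bounded length. By Lemma \ref{Lem:Montel}, this part of any $u\in\N(V^\sigma)$ avoids a tube whose size depends only on $T$. If $a$ and $b$ are regular and $r$ is small, it follows that $\N(V_r)=\N(V_0)$, and we are done.

Suppose now that $a$ or $b$ is singular. Then exactly one of $a,b,ab$ is direct. We show that $\bigcup_\sigma\N(V^\sigma)\to[0,1]$ is a finite covering.

\emph{Compactness.} Each flow preserves an exact $2$-form, and Stokes' theorem bounds the corresponding energies. By Lemma \ref{Lem:Montel} and elliptic regularity, any sequence has a subsequence converging on compact subsets of $\Sigma$ to a curve in $\R\times M$. Suppose the asymptotic convergence is not uniform at some puncture. Then suitable translates converge to a finite energy cylinder in $\R\times M$ which has the class of that puncture and is not an orbit cylinder. There are three cases.
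\begin{itemize}
\item At a regular puncture, both ends of the limit converge to the only closed orbit in its class. So its energy is zero, a contradiction.
\item At a pole, $t$ is constant on the limit. We get a homotopically nontrivial holomorphic map $\C^*\to X^\circ$, contradicting Picard's theorem.
\item At the binding, there is no closed orbit in the class $\mer$, so $w\to0$ at both ends of the limit. Its winding is $\frac12$, which is impossible at the positive end.
\end{itemize}

\emph{Regularity.} Near a singular puncture, regard $u$ as an antiperiodic solution of
\[
(dw-V^\sigma(w)\,dt)^{0,1}=0
\]
on a half-cylinder. This gives a smooth family of Fredholm problems with nondegenerate ends. The unknowns are the constant in \eqref{Eq:Z} and the map $v$. The linearization in $v$ has index $-1$, as in Proposition \ref{Prop:Linear}, so the total index is $1$.

Let $(c,\dot v)$ be in the kernel, where $c\in\C$ is the variation of $\log Z$. Put $\mathfrak n=c\,\nabla v-\dot v\,d\log Z$, the normal part of the variation. Write $f=s+it$ and $V=V^\sigma$ in a local coordinate $z$. Differentiating the equation gives
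\[
\mathfrak n_{\bar z}=\tfrac i2\big(V_w\,\overline{f'}\,\mathfrak n+V_{\bar w}\,f'\,\overline{\mathfrak n}\big).
\]
This is a Cauchy--Riemann equation for $(1,0)$-forms with values in the tangent bundle of the pages. It has the same asymptotic operators as the linearization in $v$. So it has exactly one even end, and its index is $-1-2\chi(\Sigma)=1$. By (F3) its kernel is the real line spanned by $\nabla v$, which has no zeros and has extremal winding at each end.

The form $d\log Z$ either vanishes somewhere on $\Sigma$, or decays faster than $\nabla v$ at a pole. So $\mathfrak n=0$ forces $c=0$, and then $\dot v=0$. The kernel is therefore one-dimensional, and $u$ is regular.

\emph{Openness.} A nearby solution has winding $\frac12$ on a circle far down each singular end, and has winding at least $\frac12$ at infinity. Zeros of $w$ count positively, so there are none in between. The nearby solution thus lies in $\N(V^\sigma)$.

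This proves the covering property, and Proposition \ref{Prop:Linear} gives the count. The corresponding curve in $\R\times Y$ is regular by (F3).
\end{proof}

\begin{lemma}\label{Lem:HE}
For small $r$ there is exactly one $J_0$-holomorphic cylinder of index $1$ from $\ho^k$ to $\eo^k$, up to translation. It is the $k$-fold cover of the one from $\ho$ to $\eo$.
\end{lemma}

\begin{proof}
These cylinders lie in $\R\times M$, and their energies tend to zero with $r$. Suppose they leave a fixed tube for arbitrarily small $r$. Lemma \ref{Lem:Montel} then gives a limit of zero energy, which is a closed orbit of $W_0$ in the class $\lon^k$. There is no such orbit. So the cylinders stay in the tube, where they solve the autonomous equation $\partial_s\zeta+i(\partial_t\zeta-V_r)=0$.

By (F3) they are isolated modulo translation in $s$. The circle of translations in $t$ therefore acts on each by translations in $s$, and hence acts trivially. So $\zeta$ depends only on $s$ and is an ascending gradient line of $G_r$ from the minimum to the saddle. There is exactly one such line.
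\end{proof}

\subsection{Signs}

The asymptotic operators with a given odd Conley--Zehnder index form a contractible space containing complex linear ones. So the orientation line of a flipping orbit has a preferred orientation.

For a direct orbit, the eigenfunctions with winding zero are $w=1\pm i$. Moving an exponential weight past one of them makes the index odd. This identifies the orientation line of the orbit with that of the eigenfunction, and so with that of the horizontal direction. These identifications define the symbols $q_{g,o}$ as generators of the contact homology algebra.

\begin{prop}\label{Prop:Signs}
After changing the signs of some generators, and possibly of $\hbar$, the curve of each kite contributes with the sign shown in \eqref{Eq:Main}.
\end{prop}

\begin{proof}
\emph{Curves with one even end.} Such a curve is immersed, so its determinant line is that of its normal operator. Change the weight at the even end so as to exclude the extremal eigenfunction. The new operator has index $0$ and no even end. By (F3) it can be deformed to a complex linear operator through invertible ones, so it is positively oriented.

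The sign of the curve is therefore determined by the leading coefficient of the normal part of $\partial_s$ at the even end. That is, it is determined by the side from which the curve approaches the orbit. If we orient the generator towards that side, the sign is a universal constant $\epsilon_+$ or $\epsilon_-$, according as the even end is positive or negative.

The leading coefficient never vanishes during the deformation in Proposition \ref{Prop:Deform}, so the side can be read from the kite. By \eqref{Eq:Kite}, it is $o$ at $p_a$ when $a$ is direct, and $-o$ at $p_{ab}$ when $a$ and $b$ are both flipping.

\emph{Curves with three even ends.} Let $a$ be direct, and let $b$ be any regular pivot. The determinant line of the curve is $\det\C\otimes\det D$, and the $\tau$-derivative orients the cokernel of $D$.

Let $D'$ be $D$ with the weight at the puncture $0$ relaxed so as to admit the growing eigenfunction of winding zero. Let $\varphi$ be a cutoff of this eigenfunction. By Stokes' theorem, $F(D\varphi)$ is a fixed nonzero multiple of the leading coefficient of $v$ at that puncture. By \eqref{Eq:Kite} the corner of the kite at $p_a$ lies inside one quadrant. So this coefficient is nonzero, and its sign is $o$.

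Hence $D'$ is invertible, and it defines an isomorphism between the orientation lines of $b$ and $ab$. The sign of the curve is the product of $o$, this isomorphism, and a constant depending only on whether the curve is rising or falling.

The operator $D'$ makes sense for any real value of $\deg a\ge0$. For positive values it is invertible, by the same argument applied to the solution of \eqref{Eq:Linear} in the plane. For $\deg a=0$ it is the operator of the trivial cylinder over $b$, with a removable puncture, and is again invertible. So the isomorphism is parallel transport, whether $b$ is direct or flipping. Curves with $a$ and $b$ both direct therefore obey the same rule as those with $a$ direct and $b$ flipping.

\emph{Normalization.} Relative to \eqref{Eq:Main}, the signs that we have found are:
\[
\begin{array}{c|cc}
 & a\text{ direct} & a,b\text{ flipping}\\\hline
\text{rising} & \epsilon_- & -\epsilon_+\\
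\text{falling} & \epsilon_+ & -\epsilon_-
\end{array}
\]
Since $w_2(\xi)=0$, the bundle $\xi$ has a square root. This makes $|q|=\CZ-1$ well defined modulo $4$. For every kite, $|q_{ab}|\equiv|q_a|+|q_b|+1$, where $|1|=0$. So the substitution $q\mapsto(-1)^{\binom{|q|}2}q$ changes exactly the signs in the first column. The substitution $q\mapsto(-1)^{|q|}q$ changes all four signs, and $\hbar\mapsto-\hbar$ changes the second row. Together these make all four signs positive.
\end{proof}

\subsection{An example}

This example is an illustration and is not used in the proofs. Let $X=\R^2/\Z^2$, $B=\{0\}$, $P=\emptyset$ and $\phi=-\left(\begin{smallmatrix}3&1\\2&1\end{smallmatrix}\right)$. The monodromy is conjugate to $\tau_1^3\tau_2^2$, for Dehn twists about two curves meeting once. So $Y=L(3,2)\#L(2,1)$ with its standard contact structure. Since there are no poles, $\A$ is graded by $|q_g|=\deg g-1$.

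The lifts of the fixed points to $\R^2$ form a lattice. We identify it with $\Z[\sqrt3]$ so that $xy$ is a positive multiple of the norm. The singular points are then the multiples of $3+\sqrt3$. The fixed points give $q_i$ for $i\in\Z/6$, with $q_0=1$.

The generators of degree one are the three orbits of period two. Their kites are parallelograms whose diagonal $p_b-p_a$ has positive odd norm. Listing the lattice points in such parallelograms leaves, up to units, six kites with diagonal $1$ and two with diagonal $3$. The last two cancel. Up to sign, the three differentials are
\[
q_1-q_3q_4,\qquad q_5-q_2q_3,\qquad q_1q_2-q_4q_5 .
\]
The third lies in the ideal generated by the first two, so $CH_0=\Q[q_2,q_3,q_4]$. This matches the usual picture of the connected sum, in which $L(3,2)$ contributes two orbits of degree zero and $L(2,1)$ contributes one.

\section{Proofs of the main results}\label{Sec:Proofs}

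Theorem \ref{Thm:Moduli} follows from Theorem \ref{Thm:Exist}, Propositions \ref{Prop:Forms} and \ref{Prop:Index}, and Lemma \ref{Lem:Classify}. The proof of Theorem \ref{Thm:Main} has three steps:
\begin{enumerate}
\item Section \ref{Sec:Diff} transfers the counts from $J_0$ to the contact form.
\item Section \ref{Sec:Cancel} cancels the orbits in the tubes.
\item Section \ref{Sec:Limit} lets the action bound tend to infinity.
\end{enumerate}

Let $\A^{<T}$ be the span of the monomials whose $\alpha$-action is less than $T$. We take $T$ outside the discrete set of finite sums of $\alpha$-actions and of the limits in Proposition \ref{Prop:Forms}(3). For small $r$, the set of monomials of $\alpha_r$-action less than $T$ is then independent of $r$. It is also unchanged by exchanging $\eo^k$ and $\ho^k$.

We make $\alpha_r$ nondegenerate by a $C^\infty$-small perturbation supported away from the orbits of action less than $T$. Section \ref{Sec:Index} applies without change to the perturbed form.

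\subsection{The differential}\label{Sec:Diff}

\begin{prop}\label{Prop:Diff}
Let $J$ be generic and adapted to $\alpha_r$. The virtual counts of index $1$ curves with regular ends are given by \eqref{Eq:Main}. The only terms of $\partial_{CH}$ whose output contains some $q_{\eo^k}$ are
\[
\partial_1=\sum\pm\,q_{\eo^k}\frac{\partial}{\partial q_{\ho^k}},
\]
where the sum runs over all tubes and all $k$ allowed by the action bound.
\end{prop}

\begin{proof}
Join $J_0$ to $J$ by a generic path of structures adapted to the $\lambda_\delta$, followed by the small perturbation. By Lemma \ref{Lem:Buildings}, the parametrized moduli spaces of index $1$ in question are compact modulo translation.

Curves with regular ends and positive energy are simple, so their parametrized moduli spaces are oriented cobordisms. Cylinders from $\ho^k$ to $\eo^k$ are regular throughout, by (F3). The signed counts for $J$ are thus those for $J_0$. They are given by Propositions \ref{Prop:Deform} and \ref{Prop:Signs} and by Lemma \ref{Lem:HE}. By Lemma \ref{Lem:Classify}(2) and Proposition \ref{Prop:Index}, no other curve of index $1$ has a negative end on $L$.

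It remains to treat curves with regular ends and zero energy. These are pairs of pants covering an orbit cylinder. Modulo translation they form circles, parametrized by the constant in \eqref{Eq:Z}. A decaying normal variation $(\dot x,\dot y)$ in the kernel has $d\dot x\wedge d\dot y\ge0$, with integral zero. It is therefore locally constant, and so zero. Thus each circle carries an obstruction bundle of rank one. Its Euler number vanishes, so these curves contribute nothing by (F1). This is a special case of \cite{Fabert}.
\end{proof}

\subsection{Cancelling the orbits in the tubes}\label{Sec:Cancel}

\begin{lemma}\label{Lem:Sub}
For small $r$, $(\A^{<T},\partial)$ is a subcomplex of the contact homology complex of $\alpha_r$, and $H(\A^{<T},\partial)\to CH^{<T}(\alpha_r)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $x\in\A^{<T}$. Then $\partial_{CH}x$ contains no $q_{\eo^k}$. The part of $\partial_{CH}^2x=0$ containing these variables is $\partial_1\partial_{CH}x=0$. So $\partial_{CH}x$ contains no $q_{\ho^k}$ either, and it equals $\partial x$. In particular $\partial^2=0$.

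Filter the finite-dimensional complex by the number of factors $q_{\eo^k}$. The operator $\partial_1$ raises this number by one, and the rest of $\partial_{CH}$ does not raise it. The $q_{\ho^k}$ are odd and the $q_{\eo^k}$ are even. So $\partial_1$ is a Koszul differential, and its homology over $\Q$ is $\A^{<T}$. The inclusion is thus an isomorphism on the first page of the spectral sequence.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main}}\label{Sec:Limit}

Lemma \ref{Lem:Sub} gives maps
\[
\iota_T:H(\A^{<T},\partial)\cong CH^{<T}(\alpha_r)\longrightarrow CH(Y,\xi).
\]

\emph{The map $\iota_T$ does not depend on choices.} Fix a small $r$ and any adapted $J$, and consider two sets of choices converging to $(\alpha_r,J)$. The cobordism between them can be taken to converge to the symplectization. Buildings of index $0$ in the cobordism converge to buildings of index $0$ in the symplectization. By Lemma \ref{Lem:Buildings} the limits are trivial cylinders. These are regular, so each persists as exactly one curve. By (F1), the continuation map between sufficiently close choices is therefore the identity on $\A^{<T}$.

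The space of pairs $(r,J)$ is connected, so $\iota_T$ is independent of all choices. We can then compute any finitely many of the $\iota_T$ with one small $r$. They are thus compatible with inclusions and with products, and they define an algebra map
\[
\iota:H(\A,\partial)\to CH(Y,\xi).
\]

\emph{The map $\iota$ is surjective.} By Proposition \ref{Prop:Forms}(4), there are a nondegenerate form $\alpha_*$ and a constant $C$ with $C^{-1}\alpha_*\le\alpha_r\le C\alpha_*$ for all $r$. Every class in $CH(Y,\xi)$ comes from some $CH^{<T}(\alpha_*)$. By (F2) it then comes from $CH^{<CT}(\alpha_r)$, which is $H(\A^{<CT},\partial)$ for small $r$.

\emph{The map $\iota$ is injective.} Let $x\in H(\A^{<T},\partial)$ satisfy $\iota_Tx=0$. The kernel of the map from $CH^{<CT}(\alpha_*)$ to $CH(Y,\xi)$ is finite-dimensional, so it dies in $CH^{<T'}(\alpha_*)$ for some $T'$. Now choose $r$ small in terms of $CT'$. By (F2), the map $H(\A^{<T},\partial)\to H(\A^{<CT'},\partial)$ is the composition
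\[
CH^{<T}(\alpha_r)\to CH^{<CT}(\alpha_*)\to CH^{<T'}(\alpha_*)\to CH^{<CT'}(\alpha_r).
\]
This kills $x$. \qed

\begin{proof}[Proof of Corollary \ref{Cor:SFT}]
Lemmas \ref{Lem:Classify} and \ref{Lem:Buildings} apply in all genera to buildings with no positive end on $L$. So on monomials without factors $q_{\eo^k}$, the only part of the SFT differential creating such a factor is $\partial_1$. As in Lemma \ref{Lem:Sub}, $\A^{<T}[\hbar]/\hbar^k$ is then a subcomplex. Its differential is $\partial+\hbar\Delta$, by Proposition \ref{Prop:Diff}. The inclusion is a quasi-isomorphism modulo $\hbar$, and hence modulo $\hbar^k$. The argument of Section \ref{Sec:Limit} now applies unchanged.
\end{proof}

\end{document}
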